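\documentclass[reqno,10pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbN}{{\mathbb N}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\gq}{{\mathfrak q}}
\newcommand{\om}{\omega}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
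\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Square Root Domains of Local Forms]{Stability of Square Root Domains Under Local Perturbations and Kato's Problem for Systems of Arbitrary Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed sectorial form has Kato's square root property if it is local with respect to an energy which dominates $\|\nabla^m u\|_{L^2}$ and admits smooth cutoffs. For an elliptic system $T_0$ of any order $2m$ with bounded measurable coefficients, this gives
$$
\dom\big((T_0+W)^{1/2}\big)=\dom\big(T_0^{1/2}\big)=\dom\big((T_0^*)^{1/2}\big)=\dom\big(((T_0+W)^*)^{1/2}\big),
$$
after a shift, for every perturbation $W=A_2^*A_1$ with local, form bounded factors that preserves coercivity. Sectorial matrix potentials of arbitrary size may be added as well.

In particular, we solve the square root problem for systems of every order with Dirichlet conditions on an arbitrary open set, and with arbitrary local boundary conditions on a Lipschitz domain. The proof combines a Bellman function with a partial fraction identity and uses neither Carleson measures nor stopping times.
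\end{abstract}

\maketitle

\section{Introduction} \label{s1}

This paper determines the square root domains of non-self-adjoint elliptic systems of the form
\begin{equation} \label{1.1}
(-1)^m\sum_{|\alpha|=|\beta|=m}\partial^\alpha a_{\alpha,\beta}\,\partial^\beta + A_2^*A_1+V,
\end{equation}
acting on $\bbC^N$-valued functions of $n$ variables, with $m,n,N\in\bbN$ arbitrary. The $a_{\alpha,\beta}$ are bounded measurable matrices. The operators $A_1,A_2$ are local; examples are differential operators with singular coefficients and boundary traces. The potential $V$ is a matrix with sectorial values and no restriction on its size.

Our point of departure is a question of Gesztesy, Hofmann, and Nichols \cite{GHN}. If $T_0$ and $T_0^*$ have the same square root domain, which perturbations $W=A_2^*A_1$ satisfy
\begin{equation} \label{1.2}
\dom\big((T_0+W)^{1/2}\big)=\dom\big(T_0^{1/2}\big)=\dom\big(((T_0+W)^*)^{1/2}\big)\,?
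\end{equation}
Their abstract criterion requires that
\begin{equation} \label{1.3}
\lambda^{-1}\big\|A_1(T_0+\lambda)^{-1/2}\big\|\,\big\|A_2(T_0^*+\lambda)^{-1/2}\big\|
\end{equation}
be integrable near $\lambda=\infty$. This can fail for scale-critical coefficients, which they treat by a separate argument for $m=1$ on $\bbR^n$, with first-order coefficients in $L^n+L^\infty$ and potentials in $L^{n/2}+L^\infty$.

We show that for elliptic $T_0$ the decay of \eqref{1.3} can be replaced by locality of $A_1$ and $A_2$. This is one case of a general theorem on local forms, Theorem \ref{t3.3}, which has the following consequences.

\smallskip\noindent
$(i)$ On every open set $O\subseteq\bbR^n$, the Dirichlet realization $T_0$ of the principal part of \eqref{1.1} satisfies
\begin{equation} \label{1.4}
\dom\big(T_0^{1/2}\big)=W_0^{m,2}(O)^N,\quad \big\|T_0^{1/2}u\big\|\approx\|\nabla^mu\|,
\end{equation}
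with constants independent of $O$.

\smallskip\noindent
$(ii)$ On $\bbR^n$ or on a Lipschitz domain, the square root domain equals the form domain whenever the latter is a closed subspace of $W^{m,2}$ invariant under smooth cutoffs. This covers Neumann and Navier conditions, mixed conditions with an arbitrary Dirichlet part, and pointwise linear constraints.

\smallskip\noindent
$(iii)$ In all these cases \eqref{1.2} holds for local, form bounded $A_1,A_2$, provided that the sum satisfies a G\aa rding inequality. After adding $V$, which need not be form bounded, the square root domain is still the form domain.

\smallskip
The square root problem goes back to Kato \cite{Ka61}, \cite{Ka62}. It has a negative answer for m-accretive operators by Lions \cite{Li62}, and for m-sectorial operators by McIntosh \cite{Mc72}, so some structure is indispensable. For divergence form operators on $\bbR^n$ it was solved in \cite{AHLMT02}, and for systems of higher order on $\bbR^n$ in \cite{AHMT01}; see \cite{Zh25} for a weighted version. The published results on domains known to us concern $m=1$. They treat Lipschitz domains \cite{AT03}, mixed conditions \cite{AKM06}, \cite{EHT14}, and locally uniform domains with an Ahlfors regular Dirichlet part \cite{BEH20}. We also refer to \cite{BHSTW24}, and to \cite{BR26} for Robin conditions. The second-order Dirichlet problem on general domains is addressed in the preprint \cite{BO19}; the later papers just cited retain geometric assumptions, and we make no use of that preprint. Still for $m=1$, potentials in reverse H\"older and related classes were treated in \cite{Ba18}, \cite{MT20}, and skew-symmetric coefficients in BMO in \cite{EH18}. Our emphasis is on arbitrary $m$ and on general local perturbations and constraints.

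The difficulty specific to this generality is the following. On $\bbR^n$ one approximates a function on each cube by a polynomial of degree $m$, whose energy depends only on its top coefficients. Near a rough boundary, or in the presence of $V$, the lower coefficients also carry energy. For scalar second-order equations there is just one such coefficient. In general, the energy needed to realize a polynomial on a cube is a nonnegative matrix whose eigenvalues and eigenvectors vary without control from cube to cube. The stopping time argument of \cite{AHLMT02} is not adapted to such a matrix weight.

We replace it by a Bellman function depending on a parameter $\tau$. This gives a square function estimate with a dimension-free mechanism, but for a state twisted by a matrix $\tau(G-\tau)^{-1}$. Since $G$ has bounded size, a partial fraction identity recovers the untwisted state from finitely many values of $\tau$. The idea of removing such a twist through its rational dependence on a parameter is due to Culiuc and Treil \cite{CT19}, who used it for the matrix weighted Carleson embedding theorem. The Bellman method is that of \cite{NTV99}. Resolvents serve as test functions as in \cite{AT98}, \cite{AHLMT02}, and the polynomial approximation is Dorronsoro's \cite{Do85}.

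Section \ref{s2} contains the abstract square function estimate. In Section \ref{s3} we state and prove the theorem on local forms. Section \ref{s4} applies it to \eqref{1.1}.

We close with some notation. Scalar products and forms are linear in the second argument, and $\|\cdot\|$ denotes an $L^2$-norm. The array of all derivatives of order $m$ is $\nabla^m$. If $B$ is a ball, then $cB$ is the concentric ball with $c$ times the radius. We write $X\lesssim Y$ for $X\leq CY$, and $X\approx Y$ if also $Y\lesssim X$. We set $r_0^{-m}=0$ if $r_0=\infty$.

\section{An Abstract Square Function Estimate} \label{s2}

Let $\cT$ be a countable set of nodes, each with a level $|\om|\in\bbN\cup\{0\}$, such that every node of level $k\geq1$ is a child of exactly one node of level $k-1$. The set of children of $\om$ is $\ch(\om)$. We write $\om'\succeq\om$ if $\om'$ equals $\om$ or descends from it. A seminorm is called {\it Hilbertian} if it comes from a nonnegative sesquilinear form.

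\begin{hypothesis} \label{h2.1}
Let $\cV$ be a complex vector space, $d\in\bbN$, and $C_0\geq1$. For each $\om\in\cT$, let $e_\om$, $p_\om$, $\sigma_\om$, $\gamma_\om$ be Hilbertian seminorms on $\cV$ with the following properties.\\
$(i)$ One has
\begin{equation} \label{2.1}
p_\om\leq e_\om,\quad e_\om^2=\sum_{\om'\in\ch(\om)}e_{\om'}^2,\quad p_\om^2\leq\sum_{\om'\in\ch(\om)}p_{\om'}^2 .
\end{equation}
$(ii)$ $\sum_{\om'\succeq\om}\sigma_{\om'}^2\leq C_0e_\om^2$.\\
$(iii)$ $\gamma_\om\leq C_0(p_\om+\sigma_\om)$ on $\cV$, and $p_\om\leq C_0\sigma_\om$ on a subspace of codimension at most $d$.\\
$(iv)$ For every $u\in\cV$ there is a $b\in\cV$, depending on $\om$, such that
\begin{align}
p_\om(u-b)&\leq\tfrac14p_\om(u)+C_0\sigma_\om(u), \label{2.2}\\
e_\om(b)^2+\sum_{\om'\succeq\om}\gamma_{\om'}(b)^2&\leq C_0\big[p_\om(u)^2+\sigma_\om(u)^2\big]. \label{2.3}
\end{align}
\end{hypothesis}

In the application, $e_\om$ is a localized energy and $p_\om$ is its low frequency part. The seminorm $\sigma_\om$ collects errors already known to be square summable, and $\gamma_\om$ is the quantity to be estimated.

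\begin{theorem} \label{t2.2}
Assume Hypothesis \ref{h2.1}. Then
\begin{equation} \label{2.4}
\sum_{\om\in\cT}\gamma_\om(f)^2\leq C\sum_{|\om|=0}e_\om(f)^2,\quad f\in\cV,
\end{equation}
where $C$ depends only on $C_0$ and $d$.
\end{theorem}
\begin{proof}
We fix $f$ for which the right-hand side is finite, and put $\kappa=16C_0^2$.

\smallskip\noindent
{\bf Step 1}: a finite-dimensional state space at each node.

Let $\cK_\om$ be the Hilbert space obtained from $\cV$ and the seminorm $(p_\om^2+\kappa\sigma_\om^2)^{1/2}$ by factoring out null vectors and completing. We use the same letter for an element of $\cV$ and its image in $\cK_\om$. There is a self-adjoint operator $0\leq H\leq1$ in $\cK_\om$ with
\begin{equation*}
p_\om(u)^2=(u,Hu)_{\cK_\om},\quad \kappa\sigma_\om(u)^2=(u,(1-H)u)_{\cK_\om}.
\end{equation*}
Let $\Pi_\om$ be its spectral projection for $(1/2,1]$, and let $\cE_\om$ be the range of $\Pi_\om$.

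On $\cE_\om\setminus\{0\}$ one has $p_\om^2>\kappa\sigma_\om^2$. By $(iii)$, the opposite inequality holds on a closed subspace of $\cK_\om$ of codimension at most $d$. Hence $\dim\cE_\om\leq d$, and by density $\Pi_\om$ maps $\cV$ onto $\cE_\om$. We equip $\cE_\om$ with the Hilbert norm $p_\om$. The projection $\Pi_\om$ is orthogonal for both $p_\om$ and $\sigma_\om$, and $p_\om^2\leq\kappa\sigma_\om^2$ on its kernel. Therefore
\begin{equation} \label{2.5}
p_\om(\Pi_\om u)^2\leq p_\om(u)^2\leq p_\om(\Pi_\om u)^2+\kappa\sigma_\om(u)^2 .
\end{equation}

\smallskip\noindent
{\bf Step 2}: the cost of realizing a state.

Fix $l\in\bbN$. No constant below depends on $l$. For $|\om|\leq l$ define
\begin{equation*}
J_\om(b)=e_\om(b)^2+\sum_{\om'\succeq\om,\ |\om'|<l}c_{\om'}(b),\quad
c_\om=\gamma_\om^2+\sigma_\om^2+\kappa\sum_{\om'\in\ch(\om)}\sigma_{\om'}^2 .
\end{equation*}
By $(i)$--$(iii)$, $J_\om$ is finite and is the square of a Hilbertian seminorm. Moreover,
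\begin{equation} \label{2.6}
J_\om=c_\om+\sum_{\om'\in\ch(\om)}J_{\om'},\quad|\om|<l .
\end{equation}
The quotient seminorm on $\cE_\om$ is again Hilbertian. Thus there is a self-adjoint operator $G_\om$ in $\cE_\om$ with
\begin{equation*}
(\xi,G_\om\xi)_{\cE_\om}=\inf\{J_\om(b)\,|\,b\in\cV,\ \Pi_\om b=\xi\}.
\end{equation*}
We claim that
\begin{equation} \label{2.7}
1\leq G_\om\leq C_1,\quad C_1=C_1(C_0).
\end{equation}
The lower bound follows from $J_\om(b)\geq e_\om(b)^2\geq p_\om(\Pi_\om b)^2$.

For the upper bound, let $\xi\in\cE_\om$ with $p_\om(\xi)=1$. Then $\sigma_\om(\xi)\leq1/(4C_0)$. Choose $u\in\cV$ close to $\xi$ in $\cK_\om$ and let $b$ be as in $(iv)$. If $u$ is close enough, \eqref{2.2} gives $p_\om(\xi-b)\leq2/3$, while \eqref{2.3} and $(ii)$ give $J_\om(b)\leq C'$ with $C'=C'(C_0)$. By \eqref{2.5}, $p_\om(\xi-\Pi_\om b)\leq 2/3$. The triangle inequality for the quotient seminorm now yields
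\begin{equation*}
\|G_\om\|^{1/2}\leq (C')^{1/2}+\tfrac23\|G_\om\|^{1/2}.
\end{equation*}
Since $\cE_\om$ has finite dimension, $\|G_\om\|$ is finite, and \eqref{2.7} follows.

\smallskip\noindent
{\bf Step 3}: the Bellman inequality.

For $0<\tau\leq1/2$ and $|\om|\leq l$ put
\begin{equation*}
\cB_\om^\tau=\sup_{b\in\cV}\big[\tau\,p_\om(\Pi_\om(f+b))^2-J_\om(b)\big].
\end{equation*}
With $\xi=\Pi_\om f$, this is the maximum of $\tau p_\om(\xi+\zeta)^2-(\zeta,G_\om\zeta)_{\cE_\om}$ over $\zeta\in\cE_\om$. The maximum is attained at
\begin{equation} \label{2.8}
\zeta_\tau=\tau(G_\om-\tau)^{-1}\xi .
\end{equation}
Since $\tau\leq1/2$ and $G_\om\geq1$, one has
\begin{equation} \label{2.9}
0\leq\cB_\om^\tau\leq p_\om(\xi)^2\leq e_\om(f)^2 .
\end{equation}

Let $|\om|<l$ and $b\in\cV$. By \eqref{2.1} and \eqref{2.5},
\begin{equation*}
\tau p_\om(\Pi_\om(f+b))^2\leq\sum_{\om'\in\ch(\om)}\big[\tau p_{\om'}(\Pi_{\om'}(f+b))^2+\kappa\sigma_{\om'}(f)^2+\kappa\sigma_{\om'}(b)^2\big].
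\end{equation*}
Subtracting \eqref{2.6}, we obtain
\begin{equation} \label{2.10}
\tau p_\om(\Pi_\om(f+b))^2-J_\om(b)+\gamma_\om(b)^2+\sigma_\om(b)^2\leq\sum_{\om'\in\ch(\om)}\big[\cB_{\om'}^\tau+\kappa\sigma_{\om'}(f)^2\big].
\end{equation}
Given $\eta>0$, choose $b_\tau\in\cV$ with $\Pi_\om b_\tau=\zeta_\tau$ and $J_\om(b_\tau)\leq(\zeta_\tau,G_\om\zeta_\tau)_{\cE_\om}+\eta$. Then \eqref{2.10} gives
\begin{equation} \label{2.11}
\gamma_\om(b_\tau)^2+\sigma_\om(b_\tau)^2\leq\eta+\Delta_\om^\tau,\quad
\Delta_\om^\tau:=\sum_{\om'\in\ch(\om)}\big[\cB_{\om'}^\tau+\kappa\sigma_{\om'}(f)^2\big]-\cB_\om^\tau .
\end{equation}

\smallskip\noindent
{\bf Step 4}: removal of the twist in \eqref{2.8}.

Let $\tau_j=j/(2d)$, $1\leq j\leq d$, and $Q(x)=\prod_j(x-\tau_j)$. By \eqref{2.7} there is a monic polynomial $P$ of degree $d$, with all zeros in $[1,C_1]$, such that $P(G_\om)=0$. Inserting $G_\om$ into
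\begin{equation*}
\frac{P(x)}{Q(x)}=1+\sum_{j=1}^d\frac{P(\tau_j)}{Q'(\tau_j)}\,\frac1{x-\tau_j}
\end{equation*}
shows that
\begin{equation*}
\xi=\sum_{j=1}^d\lambda_j\zeta_{\tau_j},\quad \lambda_j=-\frac{P(\tau_j)}{\tau_jQ'(\tau_j)},\quad|\lambda_j|\leq(2dC_1)^d .
\end{equation*}
Thus $u=f-\sum_j\lambda_jb_{\tau_j}$ satisfies $\Pi_\om u=0$. By \eqref{2.5} and $(iii)$, $\gamma_\om(u)\lesssim\sigma_\om(u)$. Consequently,
\begin{equation*}
\gamma_\om(f)\lesssim\sigma_\om(f)+\sum_{j=1}^d\big[\gamma_\om(b_{\tau_j})+\sigma_\om(b_{\tau_j})\big].
\end{equation*}
Using \eqref{2.11} and letting $\eta\downarrow0$, we arrive at
\begin{equation*}
\gamma_\om(f)^2\lesssim\sigma_\om(f)^2+\sum_{j=1}^d\Delta_\om^{\tau_j},\quad|\om|<l .
\end{equation*}
The numbers $\tau_j$ do not depend on $\om$, so the terms $\cB^{\tau_j}_\om$ telescope when we sum over $|\om|<l$. By \eqref{2.1} and \eqref{2.9}, their sum over any one level lies between $0$ and $\sum_{|\om|=0}e_\om(f)^2$. The terms $\sigma_\om(f)^2$ are summed by $(ii)$. Letting $l\to\infty$ proves \eqref{2.4}.
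\end{proof}

\section{The Square Root Problem for Local Forms} \label{s3}

We first describe the ambient domain. Dirichlet conditions on an arbitrary open set will be handled with $\Omega=\bbR^n$, through extension by zero.

\begin{hypothesis} \label{h3.1}
Let $\Omega\subseteq\bbR^n$ be open and connected, $r_0\in(0,\infty]$, and $K\geq1$. For all $x\in\Omega$ and $0<r<r_0$ suppose the following.\\
$(i)$ $\Omega\cap B(x,r)$ contains a ball of radius $r/K$.\\
$(ii)$ Each point of $\Omega\cap B(x,r)$ is joined to $x$ by a curve in $\Omega$ of length at most $Kr$.\\
$(iii)$ Each $u\in W^{m,2}(\Omega)$ agrees on $\Omega\cap B(x,r)$ with the sum of a polynomial of degree less than $m$ and a function $v\in W^{m,2}(\bbR^n)$ satisfying
$$
\|\nabla^mv\|_{L^2(\bbR^n)}\leq K\|\nabla^mu\|_{L^2(\Omega\cap B(x,Kr))}.
$$
\end{hypothesis}

This holds with $r_0=\infty$ for $\bbR^n$ and for the domain above a Lipschitz graph. It holds with any finite $r_0$ for a bounded Lipschitz domain. For $(iii)$, one encloses $\Omega\cap B(x,r)$ in a Lipschitz subdomain of diameter $\lesssim r$, subtracts a polynomial by Poincar\'e's inequality, and applies Stein's extension theorem \cite[Ch.\ VI]{St70}.

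For open $U\subseteq\bbR^n$ we write $\|\cdot\|_U$ for an $L^2$-norm restricted to $U$. We also set $[\varphi]_r=\max_{0\leq j\leq m}r^j\|\nabla^j\varphi\|_\infty$.

\begin{hypothesis} \label{h3.2}
In addition to Hypothesis \ref{h3.1}, let $\cV$ be a linear subspace of $W^{m,2}(\Omega)^N$. Let $D:\cV\to L^2(\ol\Omega;d\nu)^M$ be linear, where $\nu$ is a $\sigma$-finite Borel measure and $M\in\bbN$. Assume that $\cV$ is complete in the norm $\|Du\|+\|u\|$, and let $\gq$ be a sesquilinear form on $\cV$. Suppose that, for some $\Lambda\geq1$, the following hold for all $u,v\in\cV$, all open $U\subseteq\bbR^n$, and all balls $B$ centered in $\Omega$ with radius $r<r_0$.\\
$(i)$ If $u=0$ a.e.\ in $\Omega\cap U$, then $\|Du\|_U=0$.\\
$(ii)$ $\|\nabla^mu\|_U\leq\Lambda\|Du\|_U$.\\
$(iii)$ If $\varphi\in C_0^\infty(B)$, then $\varphi u\in\cV$ and
\begin{equation} \label{3.1}
\|D(\varphi u)\|\leq\Lambda[\varphi]_r\big(\|Du\|_{2B}+r^{-m}\|u\|_{2B}\big).
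\end{equation}
$(iv)$ $\Re\gq(u,u)\geq\Lambda^{-1}\|Du\|^2$ and $|\gq(v,u)|\leq\Lambda\|Dv\|\,\|Du\|$. If $v$ vanishes outside $B$, then
\begin{equation} \label{3.2}
|\gq(v,u)|+|\gq(u,v)|\leq\Lambda\|Dv\|\,\|Du\|_{2B}.
\end{equation}
\end{hypothesis}

Let $\cH$ be the closure of $\cV$ in $L^2(\Omega)^N$. The form $\gq$ is closed and sectorial in $\cH$. We denote the associated m-sectorial operator by $L$, so that $\gq(v,u)=(v,Lu)$ for $u\in\dom(L)$ and $v\in\cV$ (cf.\ \cite[Ch.\ VI]{Ka80}). The principal result of the paper is the following.

\begin{theorem} \label{t3.3}
Assume Hypothesis \ref{h3.2}. Then
\begin{equation} \label{3.3}
\dom\big(L^{1/2}\big)=\dom\big((L^*)^{1/2}\big)=\cV,
\end{equation}
and
\begin{equation} \label{3.4}
\big\|L^{1/2}u\big\|+r_0^{-m}\|u\|\approx\|Du\|+r_0^{-m}\|u\|,\quad u\in\cV .
\end{equation}
The same estimate holds for $L^*$. The constants depend only on $n,m,N,K$, and $\Lambda$.
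\end{theorem}

Hypothesis \ref{h3.2} remains valid, with $2\Lambda$ in place of $\Lambda$, if $\gq$ is replaced by $(D\,\cdot\,,D\,\cdot\,)$. We denote the corresponding self-adjoint operator by $S$, and put
\begin{equation*}
R_s^T=(1+s^{2m}T)^{-1},\quad T\in\{L,S\},\ s>0 .
\end{equation*}

We begin by constructing a tree of weights. Let $\theta\in(0,1/2]$ and $\delta\in(0,1]$ be parameters, to be fixed in this order. Let $0<t_0\leq cr_0$ be finite, where $c=c(K)$ is so small that Hypotheses \ref{h3.1} and \ref{h3.2} apply to all balls used below. Put $t_k=\theta^kt_0$.

Let $Z_k$ be a maximal $t_k$-separated subset of $\Omega$, and $\Omega_k=\{x\,|\,\dist(x,\Omega)<10t_k\}$. Choose nonnegative $\eta_a\in C_0^\infty(B(a,12t_k))$, $a\in Z_k$, with $\sum_a\eta_a=1$ on $\Omega_k$ and $[\eta_a]_{t_k}\leq C(n,m)$. Call $a,a'\in Z_k$ adjacent if $|a-a'|\leq24t_k$. The resulting graph is connected. Its distance $d_k$ satisfies
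\begin{equation} \label{3.5}
|a-a'|\leq24t_kd_k(a,a'),\quad\#\{a'\,|\,d_k(a,a')\leq j\}\lesssim(1+j)^n .
\end{equation}
For $a,z\in Z_k$ define
\begin{equation*}
h_k(a,z)=\frac{e^{-\delta d_k(a,z)}}{\sum_{z'\in Z_k}e^{-\delta d_k(a,z')}},\quad\chi_{k,z}=\sum_{a\in Z_k}h_k(a,z)\eta_a .
\end{equation*}
The nodes of level $k$ are the sequences $\om=(z_0,\dots,z_k)$ with $z_j\in Z_j$. The children of $\om$ are its extensions by one term. The weight of $\om$ is
\begin{equation*}
w_\om=\prod_{j=0}^k\chi_{j,z_j}\quad\text{on }\Omega_k .
\end{equation*}

\begin{lemma} \label{l3.4}
There is a $\theta=\theta(n,m)$ such that, for every $\delta\in(0,1]$ and $\om=(z_0,\dots,z_k)$, the following hold.\\
$(i)$ On $\ol\Omega$ one has $0<w_\om\leq1$, $\sum_{\om'\in\ch(\om)}w_{\om'}=w_\om$, and $\sum_{|\om'|=0}w_{\om'}=1$.\\
$(ii)$ If $\varphi$ is $w_\om$ or $w_\om^{1/2}$, then $|\nabla^j\varphi|\leq C(n,m)\delta t_k^{-j}\varphi$ on $\Omega_k$ for $1\leq j\leq m$.\\
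$(iii)$ If $a'$ lies on a shortest path in $Z_k$ from $z_k$ to $a$, then
$$
w_\om(a)\leq C(n,\delta)\,e^{-\delta d_k(a,a')/2}\,w_\om(a').
$$
\end{lemma}
\begin{proof}
Item $(i)$ follows from $\sum_z\chi_{k,z}=1$ on $\Omega_k$.

If the supports of $\eta_a$ and $\eta_{a'}$ meet, then $a$ and $a'$ are adjacent, and $h_k(a,z)/h_k(a',z)\in[e^{-2\delta},e^{2\delta}]$. Since $\sum_a\nabla^j\eta_a=0$ on $\Omega_k$, it follows that $|\nabla^j\log\chi_{k,z}|\lesssim\delta t_k^{-j}$ there. Summing over the levels up to $k$ and exponentiating gives $(ii)$.

The denominator of $h_k$ lies between $1$ and $C(n,\delta)$, by \eqref{3.5}. Hence $\chi_{k,z}(a)$ is comparable to $e^{-\delta d_k(a,z)}$. An edge of $Z_k$ is a segment of length at most $24t_k$ contained in $\Omega_{k-1}$. Along it, the logarithm of $\prod_{j<k}\chi_{j,z_j}$ changes by at most $C(n,m)\delta\theta$. We choose $\theta$ so that this is at most $\delta/2$. This proves $(iii)$.
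\end{proof}

By Lemma \ref{l3.4}\,$(ii)$ and Hypothesis \ref{h3.1}\,$(ii)$, the values of $w_\om$ at points of $\ol\Omega$ within a fixed multiple of $t_{|\om|}$ from each other are comparable, uniformly in $\delta$. We use this without further mention.

We write $(\cdot\,,\cdot)_\om$ and $\|\cdot\|_\om$ for $L^2$ scalar products and norms with weight $w_\om$, and set
\begin{equation*}
\|u\|_{\om,s}^2=\|Du\|_\om^2+s^{-2m}\|u\|_\om^2,\quad[D,\varphi]u=D(\varphi u)-\varphi Du .
\end{equation*}

\begin{lemma} \label{l3.5}
For sufficiently small $\delta=\delta(n,m,K,\Lambda)$ the following holds. Let $|\om|=k$, $t=t_k$, $w=w_\om$, $\rho=w^{1/2}$, $0<s\leq t$, and $u\in\cV$.\\
$(i)$ One has $\rho u,wu\in\cV$ and
\begin{align}
\|[D,\rho]u\|+\big\|\rho^{-1}[D,w]u\big\|&\lesssim\delta(s/t)\|u\|_{\om,s}, \label{3.6}\\
\big\|\rho^{-1}[D,\rho]u\big\|&\lesssim(s/t)\big(\|Du\|+s^{-m}\|u\|\big). \label{3.7}
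\end{align}
$(ii)$ For $T\in\{L,S\}$ and $g\in\cH$,
\begin{equation} \label{3.8}
\big\|R_s^Tg\big\|_{\om,s}\lesssim s^{-m}\|g\|_\om,\quad\big\|u-R_s^Tu\big\|_{\om,s}\lesssim\|Du\|_\om .
\end{equation}
$(iii)$ One has
\begin{equation} \label{3.9}
\sum_{j\geq k}t_j^{-2m}\big\|u-R_{t_j}^Su\big\|_\om^2\lesssim\|Du\|_\om^2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\{x_i\}$ be a maximal $s$-separated subset of $\Omega$, and $B_i=B(x_i,2s)$. Choose $\zeta_i\in C_0^\infty(B_i)$ with $\sum_i\zeta_i=1$ near $\ol\Omega$ and $[\zeta_i]_s\lesssim1$. Let $\varphi\in\{\rho,w\}$, and put
\begin{equation*}
\varphi_i=\varphi(x_i),\quad E_i(u)=\|Du\|_{6B_i}+s^{-m}\|u\|_{6B_i}.
\end{equation*}
Then $\sum_i\rho_i^2E_i(u)^2\lesssim\|u\|_{\om,s}^2$.

$(i)$. By \eqref{3.1}, $\|D(\zeta_i\varphi u)\|\lesssim\varphi_iE_i(u)$. The functions $D(\zeta_i\varphi u)$ vanish outside $\ol{B_i}$, so their supports have bounded overlap. Hence $\sum_i\zeta_i\varphi u$ converges in $\cV$, and its sum is $\varphi u$.

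Next, take a cutoff $\psi_i\in C_0^\infty(3B_i)$, equal to $1$ on $2B_i$, with $[\psi_i]_s\lesssim1$. Lemma \ref{l3.4}\,$(ii)$ gives $[\psi_i(\varphi-\varphi_i)]_s\lesssim\delta(s/t)\varphi_i$. By locality of $D$ and \eqref{3.1},
\begin{equation} \label{3.10}
\|D((\varphi-\varphi_i)u)\|_{2B_i}\lesssim\delta(s/t)\varphi_iE_i(u).
\end{equation}
Since $[D,\varphi]u=D((\varphi-\varphi_i)u)-(\varphi-\varphi_i)Du$, the same bound holds for $\|[D,\varphi]u\|_{B_i}$. Summing squares over $i$ proves \eqref{3.6} and \eqref{3.7}.

$(ii)$. It suffices to treat $T=L$. Suppose that $v\in\cV$ satisfies
\begin{equation} \label{3.11}
\gq(\phi,v)+s^{-2m}(\phi,v)=s^{-2m}(\phi,g)+\gq(\phi,u),\quad\phi\in\cV .
\end{equation}
We test with $\phi=wv$. By \eqref{3.1} and \eqref{3.2},
\begin{equation*}
|\gq(wv,u)|\leq\sum_i|\gq(\zeta_iwv,u)|\lesssim\sum_i\rho_i^2E_i(v)\|Du\|_{2B_i}\lesssim\|v\|_{\om,s}\|Du\|_\om .
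\end{equation*}
With $v_i=\zeta_i\rho v$ one has
\begin{equation*}
\gq(wv,v)-\gq(\rho v,\rho v)=\sum_i\big[\gq((\rho-\rho_i)v_i,v)-\gq(v_i,(\rho-\rho_i)v)\big].
\end{equation*}
By \eqref{3.1}, \eqref{3.2}, and \eqref{3.10}, the $i$th term is bounded by $C\delta\rho_i^2E_i(v)^2$. Coercivity and \eqref{3.6} therefore give
\begin{equation*}
\Re\gq(wv,v)\geq(2\Lambda)^{-1}\|Dv\|_\om^2-C\delta\|v\|_{\om,s}^2,
\end{equation*}
with $C$ independent of $\delta$. We now fix $\delta$ so small that the last term can be absorbed, and obtain
\begin{equation*}
\|v\|_{\om,s}\lesssim s^{-m}\|g\|_\om+\|Du\|_\om .
\end{equation*}
The solution of \eqref{3.11} is $R_s^Lg$ if $u=0$, and $u-R_s^Lu$ if $g=0$. This proves \eqref{3.8}.

$(iii)$. For $F\in L^2(\ol\Omega;d\nu)^M$ let $U_sF=s^{-m}y$, where $y\in\cV$ solves
\begin{equation*}
(D\phi,Dy)+s^{-2m}(\phi,y)=(D\phi,F),\quad\phi\in\cV .
\end{equation*}
If $D=YS^{1/2}$ is the polar decomposition, then $U_s=s^mS^{1/2}R_s^SY^*$. By the spectral theorem, $\sum_j\|U_{t_j}F\|^2\lesssim\|F\|^2$.

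Now let $v=u-R_s^Su$. Using the equation for $v$ with the test function $\rho\phi$, one finds
\begin{align*}
&(D\phi,D(\rho v))+s^{-2m}(\phi,\rho v)\\
&\quad=(D\phi,\rho Du)+(D\phi,[D,\rho]v)+([D,\rho]\phi,Du-Dv).
\end{align*}
By \eqref{3.6}--\eqref{3.8}, the last two terms are bounded by
$C(s/t)\|Du\|_\om(\|D\phi\|+s^{-m}\|\phi\|)$. The energy estimate for $\rho v-s^mU_s(\rho Du)$ thus gives
\begin{equation*}
s^{-m}\|v\|_\om\leq\|U_s(\rho Du)\|+C(s/t)\|Du\|_\om .
\end{equation*}
Take $s=t_j$, square, and sum over $j\geq k$.
\end{proof}

From now on $\theta$ and $\delta$ are fixed. The next lemma supplies the finite codimension required in Hypothesis \ref{h2.1}. Here we use the lower bound for $D$ in Hypothesis \ref{h3.2}\,$(ii)$.

For $a\in Z_k$ let $P_au$ be the $\bbC^N$-valued polynomial of degree at most $m$ closest to $u$ in $L^2(\Omega\cap B(a,30t_k))^N$. It depends linearly on $u$. Put
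\begin{equation*}
\beta_{k,a}(u)=t_k^{-m}\|u-P_au\|_{L^2(\Omega\cap B(a,30t_k))},\quad
\beta_\om(u)^2=\sum_{a\in Z_k}w_\om(a)\beta_{k,a}(u)^2,\quad|\om|=k .
\end{equation*}

\begin{lemma} \label{l3.6}
Let $\om=(z_0,\dots,z_k)$ and $u\in\cV$.\\
$(i)$ $\sum_{\om'\succeq\om}\beta_{\om'}(u)^2\lesssim\|Du\|_\om^2$.\\
$(ii)$ If $P_{z_k}u=0$, then $t_k^{-m}\|u\|_\om\lesssim\beta_\om(u)$.
\end{lemma}
\begin{proof}
$(i)$. By Lemma \ref{l3.4}\,$(i)$, the sum equals $\sum_{j\geq k}\sum_{a\in Z_j}w_\om(a)\beta_{j,a}(u)^2$. Fix $a_0\in Z_k$, and let $v$ be given by Hypothesis \ref{h3.1}\,$(iii)$ for the ball $B(a_0,31t_k)$. Let $v_j$ be obtained by restricting the Fourier transform of $v$ to $|\xi|\leq1/t_j$. For $j\geq k$ and $a\in Z_j\cap B(a_0,t_k)$, Poincar\'e's inequality on a ball gives
\begin{equation*}
\beta_{j,a}(u)\lesssim t_j^{-m}\|v-v_j\|_{L^2(B(a,30t_j))}+t_j\big\|\nabla^{m+1}v_j\big\|_{L^2(B(a,30t_j))}.
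\end{equation*}
For fixed $j$ these balls have bounded overlap. Also,
\begin{equation*}
\sum_{t_j|\xi|>1}t_j^{-2m}+\sum_{t_j|\xi|\leq1}t_j^2|\xi|^{2m+2}\lesssim|\xi|^{2m}.
\end{equation*}
Plancherel's theorem and Hypothesis \ref{h3.2}\,$(ii)$ therefore yield
\begin{equation*}
\sum_{j\geq k}\ \sum_{a\in Z_j\cap B(a_0,t_k)}\beta_{j,a}(u)^2\lesssim\|\nabla^mv\|^2\lesssim\|Du\|_{B(a_0,31Kt_k)}^2 .
\end{equation*}
Multiply by $w_\om(a_0)$ and sum over $a_0\in Z_k$.

$(ii)$. Write $t=t_k$. Let $a',a''\in Z_k$ be adjacent. Both $P_{a'}u$ and $P_{a''}u$ approximate $u$ on $\Omega\cap B(a',t)$, and this set contains a ball of radius $t/K$. By the growth of polynomials and \eqref{3.5}, for every $a\in Z_k$,
\begin{equation*}
t^{-m}\|P_{a'}u-P_{a''}u\|_{L^2(B(a,t))}\lesssim(1+d_k(a,a'))^m\big[\beta_{k,a'}(u)+\beta_{k,a''}(u)\big].
\end{equation*}
We sum along a shortest path from $z_k$ to $a$, and use $P_{z_k}u=0$ and Lemma \ref{l3.4}\,$(iii)$. This gives
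\begin{align*}
&t^{-m}w_\om(a)^{1/2}\|u\|_{B(a,t)}\\
&\quad\lesssim\sum_{a'\in Z_k}(1+d_k(a,a'))^me^{-\delta d_k(a,a')/4}\,w_\om(a')^{1/2}\beta_{k,a'}(u).
\end{align*}
By \eqref{3.5} and Schur's test, the kernel on the right defines a bounded operator on $\ell^2(Z_k)$. The balls $B(a,t)$ cover $\Omega$, so $(ii)$ follows.
\end{proof}

We can now define the seminorms to which Theorem \ref{t2.2} will be applied. For $|\om|=k$ and $t=t_k$ put
\begin{align*}
e_\om(u)&=\|Du\|_\om,\\
p_\om(u)&=\sup\big\{|(Dg,Du)_\om|\ \big|\ g\in\dom(S),\ \|Dg\|_\om^2+t^{2m}\|Sg\|_\om^2\leq1\big\},\\
\alpha_\om(u)^2&=\sum_{j\geq k}\theta^{j-k}t_j^{-2m}\big\|u-R_{t_j}^Su\big\|_\om^2,\\
\sigma_\om(u)^2&=\alpha_\om(u)^2+\beta_\om(u)^2,\\
\gamma_\om(u)&=t^{-m}\big\|u-R_t^Lu\big\|_\om .
\end{align*}
All of them are Hilbertian. For $p_\om$ this follows from the Riesz representation theorem.

\begin{lemma} \label{l3.7}
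Let $|\om|=k$, $t=t_k$, $u\in\cV$, and $g=R_t^Su$. Then
\begin{align}
p_\om(u)&\lesssim(s/t)\|u\|_{\om,s},\quad0<s\leq t, \label{3.12}\\
p_\om(u-g)&\lesssim\alpha_\om(u), \label{3.13}\\
p_\om(u)&\lesssim t^{-m}\|u\|_\om+\alpha_\om(u), \label{3.14}\\
\|Dg\|_\om&\lesssim p_\om(u)+\alpha_\om(u). \label{3.15}
\end{align}
\end{lemma}
\begin{proof}
For $\phi\in\dom(S)$ and $w=w_\om$ one has
\begin{equation*}
(D\phi,Du)_\om=(S\phi,wu)-(D\phi,[D,w]u).
\end{equation*}
Thus \eqref{3.12} follows from \eqref{3.6} and $t^{-m}\leq(s/t)s^{-m}$.

By the resolvent identity,
\begin{equation*}
u-g=\sum_{j\geq k}\big(R^S_{t_{j+1}}-R^S_{t_j}\big)u=(1-\theta^{2m})\sum_{j\geq k}R^S_{t_{j+1}}\big(u-R^S_{t_j}u\big),
\end{equation*}
with convergence in $\cV$. Apply \eqref{3.12} and \eqref{3.8}, with $s=t_{j+1}$, to the $j$th term. This gives
\begin{equation*}
p_\om(u-g)\lesssim\sum_{j\geq k}\theta^{j-k}t_j^{-m}\big\|u-R^S_{t_j}u\big\|_\om\lesssim\alpha_\om(u),
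\end{equation*}
which is \eqref{3.13}. By \eqref{3.12} and \eqref{3.8} with $s=t$, one also has $p_\om(g)\lesssim t^{-m}\|u\|_\om$. Hence \eqref{3.14} holds.

Finally, $t^m\|Sg\|_\om=t^{-m}\|u-g\|_\om\leq\alpha_\om(u)$. Testing the definition of $p_\om(g)$ with $g$ itself gives
\begin{equation*}
\|Dg\|_\om^2\leq p_\om(g)\big(\|Dg\|_\om+\alpha_\om(u)\big).
\end{equation*}
Together with \eqref{3.13}, this proves \eqref{3.15}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3.3}]
We verify Hypothesis \ref{h2.1} with $d=N\binom{n+m}{m}$. Throughout, $|\om|=k$, $t=t_k$, $u\in\cV$, and $g=R_t^Su$.

\smallskip\noindent
{\it Item $(i)$.} The first two relations in \eqref{2.1} are immediate. For the third, let $\phi\in\dom(S)$. By Lemma \ref{l3.4}\,$(i)$,
\begin{align*}
|(D\phi,Du)_\om|&\leq\sum_{\om'\in\ch(\om)}p_{\om'}(u)\big(\|D\phi\|_{\om'}^2+t_{k+1}^{2m}\|S\phi\|_{\om'}^2\big)^{1/2}\\
&\leq\bigg(\sum_{\om'\in\ch(\om)}p_{\om'}(u)^2\bigg)^{1/2}\big(\|D\phi\|_\om^2+t^{2m}\|S\phi\|_\om^2\big)^{1/2}.
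\end{align*}

\smallskip\noindent
{\it Item $(ii)$.} The weights of the descendants of $\om$ at any fixed level add up to $w_\om$. Hence, by \eqref{3.9},
\begin{equation*}
\sum_{\om'\succeq\om}\alpha_{\om'}(u)^2=\sum_{l\geq k}\sum_{j\geq l}\theta^{j-l}t_j^{-2m}\big\|u-R^S_{t_j}u\big\|_\om^2\lesssim\|Du\|_\om^2 .
\end{equation*}
The corresponding bound for $\beta$ is Lemma \ref{l3.6}\,$(i)$.

\smallskip\noindent
{\it Item $(iii)$.} By \eqref{3.8} and \eqref{3.15},
\begin{equation*}
\gamma_\om(u)\leq\gamma_\om(u-g)+\gamma_\om(g)\lesssim t^{-m}\|u-g\|_\om+\|Dg\|_\om\lesssim p_\om(u)+\alpha_\om(u).
\end{equation*}
The subspace $\{u\in\cV\,|\,P_{z_k}u=0\}$ has codimension at most $d$. On it, $p_\om\lesssim\sigma_\om$ by \eqref{3.14} and Lemma \ref{l3.6}\,$(ii)$.

\smallskip\noindent
{\it Item $(iv)$.} Let $0<\varepsilon<1$ and $b=R^L_{\varepsilon t}g$. By \eqref{3.8} and \eqref{3.15},
\begin{equation} \label{3.16}
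\|g-b\|_{\om,\varepsilon t}\lesssim\|Dg\|_\om\lesssim p_\om(u)+\alpha_\om(u),
\end{equation}
uniformly in $\varepsilon$. Hence \eqref{3.12} and \eqref{3.13} give
\begin{equation*}
p_\om(u-b)\leq C\alpha_\om(u)+C\varepsilon\big[p_\om(u)+\alpha_\om(u)\big].
\end{equation*}
We fix $\varepsilon$ with $C\varepsilon\leq1/4$, which gives \eqref{2.2}. Since $Lb=(\varepsilon t)^{-2m}(g-b)$, estimate \eqref{3.16} also shows that
\begin{equation*}
\|Db\|_\om+t^m\|Lb\|_\om\lesssim p_\om(u)+\alpha_\om(u).
\end{equation*}
If $\om'\succeq\om$ has level $j$, then \eqref{3.8} gives
\begin{equation*}
\gamma_{\om'}(b)=t_j^m\big\|R^L_{t_j}Lb\big\|_{\om'}\lesssim t_j^m\|Lb\|_{\om'}.
\end{equation*}
Thus $\sum_{\om'\succeq\om}\gamma_{\om'}(b)^2\lesssim t^{2m}\|Lb\|_\om^2$, and \eqref{2.3} follows.

\smallskip
Theorem \ref{t2.2} now applies. Since the weights at each level add up to $1$, it states that
\begin{equation*}
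\sum_{k\geq0}t_k^{-2m}\big\|u-R^L_{t_k}u\big\|^2\lesssim\|Du\|^2,\quad u\in\cV,
\end{equation*}
uniformly in $t_0\leq cr_0$. Integrating over $t_0\in[\theta r,r]$ with respect to $dt_0/t_0$ bounds the corresponding integral over $0<t<r$. If $r_0<\infty$, take $r=cr_0$ and use $\|u-R_t^Lu\|\leq2\|u\|$ for $t>r$. Otherwise let $r\to\infty$. In both cases,
\begin{equation} \label{3.17}
\int_0^\infty\frac{dt}t\,\big\|t^mL(1+t^{2m}L)^{-1}u\big\|^2\lesssim\|Du\|^2+r_0^{-2m}\|u\|^2 .
\end{equation}

Every m-accretive operator $L$ satisfies McIntosh's quadratic estimate
\begin{equation*}
\|f\|^2\approx\int_0^\infty\frac{ds}s\,\big\|(sL)^{1/2}(1+sL)^{-1}f\big\|^2,\quad f\in\ol{\operatorname{ran}(L)},
\end{equation*}
with absolute constants; see \cite[Theorems F and G]{ADM96} or \cite[Ch.\ 7]{Ha06}. Taking $f=L^{1/2}u$ with $u\in\dom(L)$, we deduce from \eqref{3.17} that
\begin{equation} \label{3.18}
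\big\|L^{1/2}u\big\|\lesssim\|Du\|+r_0^{-m}\|u\| .
\end{equation}
As $\dom(L)$ is dense in $\cV$, it follows that $\cV\subseteq\dom\big(L^{1/2}\big)$ and that \eqref{3.18} holds on $\cV$. The adjoint form also satisfies Hypothesis \ref{h3.2}, so the same is true for $L^*$.

The converse follows by the duality argument of \cite{Ka62}, \cite{Li62}. For $u\in\dom(L)$,
\begin{equation*}
\Lambda^{-1}\|Du\|^2\leq\Re\big((L^*)^{1/2}u,L^{1/2}u\big)\lesssim\big(\|Du\|+r_0^{-m}\|u\|\big)\big\|L^{1/2}u\big\| .
\end{equation*}
Hence $\|Du\|\lesssim\big\|L^{1/2}u\big\|+r_0^{-m}\|u\|$. Since $\dom(L)$ is a core for $L^{1/2}$ and $\cV$ is complete, $\dom\big(L^{1/2}\big)\subseteq\cV$. Interchanging $L$ and $L^*$ completes the proof.
\end{proof}

\section{Applications to Elliptic Systems of Arbitrary Order} \label{s4}

We now return to the operator \eqref{1.1}. A linear map $A$ from a space of functions on $\Omega$ into $L^2(\ol\Omega;d\mu)^{M'}$ is called {\it local} if, for every open $U\subseteq\bbR^n$, $Au$ vanishes $\mu$-a.e.\ in $U$ whenever $u$ vanishes a.e.\ in $\Omega\cap U$. Here $\mu$ may be any $\sigma$-finite Borel measure.

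\begin{hypothesis} \label{h4.1}
Assume Hypothesis \ref{h3.1}, and let $\Lambda\geq1$.\\
$(i)$ Let $\cW$ be a closed subspace of $W^{m,2}(\Omega)^N$ with $\varphi\cW\subseteq\cW$ for all $\varphi\in C_0^\infty(\bbR^n)$.\\
$(ii)$ Let $a_{\alpha,\beta}:\Omega\to\bbC^{N\times N}$ be measurable with $|a_{\alpha,\beta}|\leq\Lambda$, and put
\begin{equation*}
\gq_0(v,u)=\sum_{|\alpha|=|\beta|=m}\big(\partial^\alpha v,a_{\alpha,\beta}\,\partial^\beta u\big),\quad u,v\in\cW .
\end{equation*}
$(iii)$ Let $V:\Omega\to\bbC^{N\times N}$ be measurable, with $|\Im(\xi,V(x)\xi)|\leq\Lambda\Re(\xi,V(x)\xi)$ for all $\xi\in\bbC^N$ and a.e.\ $x$. Put
$$
X=((V+V^*)/2)^{1/2},\quad\cV=\big\{u\in\cW\,\big|\,Xu\in L^2(\Omega)^N\big\}.
$$
$(iv)$ Let $A_1,A_2:\cV\to L^2(\ol\Omega;d\mu)^{M'}$ be local, with
\begin{equation*}
\|A_1u\|+\|A_2u\|\leq\Lambda\big(\|\nabla^mu\|+\|Xu\|+r_0^{-m}\|u\|\big),\quad u\in\cV .
\end{equation*}
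$(v)$ Suppose that the form
\begin{equation*}
\gq_T(v,u)=\gq_0(v,u)+(A_2v,A_1u)+\int_\Omega d^nx\,(v,Vu)_{\bbC^N},\quad u,v\in\cV,
\end{equation*}
satisfies
\begin{equation} \label{4.1}
\Re\gq_T(u,u)\geq\Lambda^{-1}\big(\|\nabla^mu\|^2+\|Xu\|^2\big)-\Lambda r_0^{-2m}\|u\|^2,\quad u\in\cV .
\end{equation}
\end{hypothesis}

\begin{theorem} \label{t4.2}
Assume Hypothesis \ref{h4.1}. Then $\gq_T$ is closed and sectorial. Let $T$ be the associated operator in the closure of $\cV$ in $L^2(\Omega)^N$, and let $E=(\Lambda+1)r_0^{-2m}$. Then
\begin{equation*}
\dom\big((T+E)^{1/2}\big)=\dom\big((T^*+E)^{1/2}\big)=\cV,
\end{equation*}
and
\begin{equation} \label{4.2}
\big\|(T+E)^{1/2}u\big\|\approx\|\nabla^mu\|+\|Xu\|+r_0^{-m}\|u\|,\quad u\in\cV,
\end{equation}
with constants depending only on $n,m,N,K$, and $\Lambda$.
\end{theorem}
\begin{proof}
We apply Theorem \ref{t3.3} to $\gq=\gq_T+E(\cdot\,,\cdot)$ and
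\begin{equation*}
Du=\big(\nabla^mu,\ Xu,\ A_1u,\ A_2u,\ r_0^{-m}u\big).
\end{equation*}
After multiplying the components by square roots of densities, $D$ takes values in a single space $L^2(\ol\Omega;d\nu)^M$, with $\nu=d^nx+\mu$. By Hypothesis \ref{h4.1}\,$(iv)$, $\|Du\|$ is comparable to the right-hand side of \eqref{4.2}. Items $(i)$ and $(ii)$ of Hypothesis \ref{h3.2} are clear.

Let $x\in\Omega$ and $r<r_0$. Apply the usual interpolation and Poincar\'e inequalities on $B(x,r)$ to the extension from Hypothesis \ref{h3.1}\,$(iii)$, measuring its $L^2$-norm on the ball from Hypothesis \ref{h3.1}\,$(i)$. This gives
\begin{equation} \label{4.3}
\sum_{j=0}^mr^{j-m}\|\nabla^ju\|_{B(x,r)}\lesssim\|\nabla^mu\|_{B(x,Kr)}+r^{-m}\|u\|_{B(x,r)} .
\end{equation}
Summing \eqref{4.3} at one fixed scale shows that $\|\nabla^mu\|+\|u\|$ is equivalent to the norm of $W^{m,2}(\Omega)^N$. Hence $\cV$ is complete.

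Now let $B$ be a ball of radius $r<r_0$ centered in $\Omega$, and $\varphi\in C_0^\infty(B)$. Cover $\Omega\cap B$ by boundedly many balls of radius $r/K$ centered in $\Omega\cap B$. Then \eqref{4.3} and Leibniz's rule give
\begin{equation*}
\|\nabla^m(\varphi u)\|\lesssim[\varphi]_r\big(\|\nabla^mu\|_{2B}+r^{-m}\|u\|_{2B}\big).
\end{equation*}
The components $X(\varphi u)$ and $r_0^{-m}\varphi u$ are estimated pointwise. The components $A_j(\varphi u)$ are estimated by applying Hypothesis \ref{h4.1}\,$(iv)$ to $\varphi u$. This proves \eqref{3.1}.

Sectoriality of $V$ implies $|(\xi,V\zeta)|\leq(1+\Lambda)|X\xi|\,|X\zeta|$. Therefore
\begin{equation*}
|\gq(v,u)|\lesssim\int d\nu\,|Dv|\,|Du| .
\end{equation*}
Together with locality of $D$ and \eqref{4.1}, this gives Hypothesis \ref{h3.2}\,$(iv)$. Finally, \eqref{4.1} implies
\begin{equation*}
r_0^{-2m}\|u\|^2\leq\Re\gq(u,u)\lesssim\|Du\|\,\big\|(T+E)^{1/2}u\big\|,
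\end{equation*}
by the upper bound for the adjoint. So \eqref{3.4} reduces to \eqref{4.2}.
\end{proof}

The first consequence concerns Dirichlet boundary conditions.

\begin{corollary} \label{c4.3}
Let $O\subseteq\bbR^n$ be any nonempty open set. Let $a_{\alpha,\beta}$ be measurable on $O$, with $|a_{\alpha,\beta}|\leq\Lambda$ and
$$
\Re\gq_0(u,u)\geq\Lambda^{-1}\|\nabla^mu\|^2,\quad u\in C_0^\infty(O)^N .
$$
Let $V\in L^1_{\rm loc}(O)^{N\times N}$ be sectorial as in Hypothesis \ref{h4.1}\,$(iii)$. Let $T$ be the form sum in $L^2(O)^N$ of $V$ and the Dirichlet realization of $(-1)^m\sum\partial^\alpha a_{\alpha,\beta}\partial^\beta$. Then
\begin{equation*}
\dom\big(T^{1/2}\big)=\dom\big((T^*)^{1/2}\big)=\big\{u\in W_0^{m,2}(O)^N\,\big|\,Xu\in L^2(O)^N\big\},
\end{equation*}
and $\big\|T^{1/2}u\big\|\approx\|\nabla^mu\|+\|Xu\|$. The constants depend only on $n,m,N$, and $\Lambda$.
\end{corollary}
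\begin{proof}
Extend all functions and coefficients by zero. Apply Theorem \ref{t4.2} with $\Omega=\bbR^n$, $r_0=\infty$, $\cW=W_0^{m,2}(O)^N$, and $A_1=A_2=0$. Since $\cV\supseteq C_0^\infty(O)^N$, its closure is $L^2(O)^N$.
\end{proof}

The second consequence answers the question \eqref{1.2} for perturbations with local factors.

\begin{corollary} \label{c4.4}
Assume Hypothesis \ref{h4.1}\,$(i)$, $(ii)$, and let $A_1,A_2$ be local operators which are bounded on $\cW$. Suppose that both $\gq_0$ and $\gq_0+(A_2\,\cdot\,,A_1\,\cdot\,)$ satisfy a G\aa rding inequality
$$
\Re\gq(u,u)\geq c_1\|\nabla^mu\|^2-c_2\|u\|^2,\quad u\in\cW,
$$
with $c_1>0$. Denote the associated operators by $T_0$ and $T_0+_{\gq}A_2^*A_1$. Then, for all sufficiently large $E$,
\begin{align*}
&\dom\big((T_0+_\gq A_2^*A_1+E)^{1/2}\big)=\dom\big((T_0+E)^{1/2}\big)=\cW\\
&\quad=\dom\big((T_0^*+E)^{1/2}\big)=\dom\big(((T_0+_\gq A_2^*A_1)^*+E)^{1/2}\big).
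\end{align*}
\end{corollary}
\begin{proof}
Decreasing $r_0$ if necessary, we may assume that it is finite. Apply Theorem \ref{t4.2} with $V=0$ and $\Lambda$ large, once with and once without $A_1,A_2$.
\end{proof}

The G\aa rding inequality for the sum is automatic if $A_2^*A_1$ has form bound less than one relative to $\Re\gq_0$. No rate of decay in \eqref{1.3} is needed.

\begin{remark} \label{r4.5}
$(i)$ On a Lipschitz domain $\Omega$, admissible spaces $\cW$ include $W^{m,2}(\Omega)^N$ and $W^{m,2}(\Omega)^N\cap W_0^{j,2}(\Omega)^N$, $1\leq j\leq m$. One may also take the closure of the smooth functions vanishing near an arbitrary closed subset of $\ol\Omega$. Constraints $u(x)\in F(x)$, with subspaces $F(x)\subseteq\bbC^N$, may be imposed a.e.\ in $\Omega$ or on $\partial\Omega$. Robin terms are obtained by letting $A_1,A_2$ involve traces.\\
$(ii)$ Let $n>2m$. Consider lower order terms $(-1)^{|\alpha|}\partial^\alpha b_{\alpha,\beta}\partial^\beta$, with $|\alpha|,|\beta|\leq m$ and $|\alpha|+|\beta|<2m$, at the critical index
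$$
b_{\alpha,\beta}\in L^{n/(2m-|\alpha|-|\beta|)}+L^\infty .
$$
The unbounded part factors into functions in $L^{n/(m-|\alpha|)}$ and $L^{n/(m-|\beta|)}$. By Sobolev's inequality the corresponding local operators are bounded on $W^{m,2}$. Splitting off a part of small norm shows that the perturbation is infinitesimally form bounded. Hence Corollary \ref{c4.4} applies, for Dirichlet conditions on any open set and for all the conditions in $(i)$. For $m=N=1$ on $\bbR^n$ this is the domain identity of \cite[Sect.\ 4]{GHN}.\\
$(iii)$ Scale invariant coefficients, such as $|x|^{-2m}$ or $\dist(x,\partial O)^{-2m}$, are admissible whenever the corresponding Hardy inequality and \eqref{4.1} hold. With $r_0=\infty$, Theorem \ref{t4.2} gives a homogeneous estimate. It requires coercivity of the sum, but no smallness of the individual terms.\\
$(iv)$ We make no claim for nonlocal or non-sectorial perturbations, nor for Neumann conditions on domains violating Hypothesis \ref{h3.1}.
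\end{remark}

\end{document}
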